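# A $\nu^{1/2}$ stability threshold for three-dimensional stratified Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Boussinesq equations near stably stratified Couette flow on $\mathbb T\times\mathbb R^2$, with viscosity and thermal diffusivity of comparable size $\nu$ and buoyancy frequency $\beta>0$. We prove global stability for sufficiently regular Sobolev perturbations of size $\nu^{\gamma_\beta}|\ln\nu|^{-5}$. Here $\gamma_\beta=\frac12$ if $\beta^2\ge\frac3{16}$, and $\gamma_\beta=\frac13(1+\sqrt{1-4\beta^2})<\frac23$ otherwise. The best previous exponent was $\frac23$. For $\beta>\frac12$ the solution has the linear inviscid damping rates, and we show that $\frac12$ is the optimal exponent for these estimates.

## 1. Introduction

Write $D=\partial_t+y\partial_x$. A perturbation $f=(u,\theta)$ of stratified Couette flow on $\mathbb T\times\mathbb R^2$ solves
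$$\mathcal L(f,p)=-u\cdot\nabla f,\qquad \operatorname{div}u=0,\qquad f(0)=f_{in},\tag{1.1}$$
where
$$\mathcal L(f,p)=\big(Du+u^2e_1+\beta\theta e_2+\nabla p-\kappa\Delta u,\ \ D\theta-\beta u^2-\mu\Delta\theta\big).$$
Throughout, $\beta>0$, $\nu=\min\{\kappa,\mu\}$ and $\max\{\kappa,\mu\}\le C_1\nu$.

We write $g_0$ for the $x$-average of $g$, and $g_{\ne}=g-g_0$. The $L^2$ norm is $\|\cdot\|$, and
$$\|g(t)\|_m=\|g(t,x+ty,y,z)\|_{H^m}.$$

### Previous results

Coti Zelati and Del Zotto [6] studied the linearized problem. On $\mathbb T\times\mathbb R\times\mathbb T$, for $\beta>\frac12$, Coti Zelati, Del Zotto and Widmayer [7] proved nonlinear stability at size $\nu^{11/12}$.

The best result I know for (1.1) is due to Chen and Zhang [5]. For all $\beta>0$, $s\ge4$ and small $a_0>0$, they prove stability when
$$\|\langle\nabla_{x,z}\rangle f_{in}\|_{H^{s+1}}+\|\langle\partial_z\rangle (f_{in})_0\|_{W^{s,1}}\ll\nu^{2/3}|\ln\nu|^{-2-2a_0}.$$
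They obtain $t^{-1}$ damping of $u^2_{\ne}$. For $\beta>\frac12$, they state that the linear rates $t^{-3/2}$ for $u^2_{\ne}$ and $t^{-1/2}$ for $\theta_{\ne}$ hold at size $\nu^{3/4+}$. They ask whether these rates hold at size $\nu^{2/3+}$, and how the rates and the threshold depend on $\beta$.

The exponent $\frac23$, up to small losses, was also obtained for related rotating systems [9, 10].

### Results

Put $\sigma=\sqrt{1/4-\beta^2}$ if $\beta<\frac12$, and $\sigma=0$ if $\beta>\frac12$. If $\beta=\frac12$, fix any $\sigma\in(0,\frac14]$. Define
$$\gamma_\beta=\max\Big\{\frac12,\frac{1+2\sigma}3\Big\}.$$

**Theorem 1.** Let $\beta>0$, $C_1\ge1$, and let $n\ge10$ be an integer. There are $N,\nu_0,c,C>0$ with the following property. If $\nu\le\nu_0$, $\operatorname{div}u_{in}=0$ and
$$\epsilon:=\|f_{in}\|_{H^N}\le\nu^{\gamma_\beta}|\ln\nu|^{-5},$$
then (1.1) has a unique global solution in $C([0,\infty);H^n)$, and
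$$\|f_0\|_{L^\infty H^n}+\nu^{1/2}\|\nabla f_0\|_{L^2H^n}\le C\epsilon,\tag{1.2}$$
$$\|u_{\ne}\|_n+\langle t\rangle^{\frac12-\sigma}\|\theta_{\ne}\|_n+\langle t\rangle^{\frac32-\sigma}\|u^2_{\ne}\|_n\le C\epsilon\, e^{-c\nu^{1/3}t}.\tag{1.3}$$

**Theorem 2.** Let $\beta>\frac12$, $0<\gamma<\frac12$ and $\epsilon=\nu^\gamma$. There is a fixed divergence-free Schwartz field $v$ with the following property. For every $C$ and all sufficiently small $\nu$, no solution with $f_{in}=\epsilon(v,0)$ satisfies
$$\|f\|_{10}+\langle t\rangle^{1/2}\|\theta_{\ne}\|_{10}+\langle t\rangle^{3/2}\|u^2_{\ne}\|_{10}\le C\epsilon\qquad\text{on }[0,\nu^{-1/3}].\tag{1.4}$$

The following points are new.

- The exponent is below $\frac23$ for every $\beta>0$. It equals $\frac12$ for $\beta^2\ge\frac3{16}$.
- For $\beta\neq\frac12$, the damping rates are those of the linear theory [6, 12]. For $\beta=\frac12$ they hold with an arbitrarily small loss.
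- No $L^1$ hypothesis is needed.
- For $\beta>\frac12$, Theorem 1 is false with any smaller exponent, however large $N$ is.

Theorem 1 requires more derivatives than [5]: $N$ is independent of $\nu$, but large. Theorem 2 concerns the estimates (1.2)–(1.3). It does not assert transition to turbulence.

### Method

The obstacle at $\frac23$ is that $\partial_yu^{1}$ and $\partial_yu^3$ grow like $\epsilon t$. We treat them as part of the background shear. Two explicit normal forms turn their leading effect into an operator that is skew-adjoint for the wave action of the internal waves (cf. [4]). This gives a linear stability estimate with only a polynomial loss in $\nu$ (Section 3). We absorb that loss with a high-order approximate solution, in the spirit of Grenier [8].

We also use these known ideas:

- the cross term in the energy [3, 6], and ghost weights [2];
- good unknowns [1] and normal forms [11];
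- the splitting into waves and potential vorticity (see for example [13]);
- a switching time of order $\nu^{-1/3}|\ln\nu|$, which also appears in [9];
- the better dispersion of certain zero-mode components [10];
- the unknown $u_0^1+\theta_0/\beta$ and the substitution $\beta u_0^2\approx\partial_t\theta_0$, as in [5].

### Conventions

Set
$$\ell=|\ln\nu|,\qquad\delta=\nu^{2\gamma_\beta-1},\qquad T_*=K\nu^{-1/3}\ell .$$
In Sections 2–6 we have $\epsilon\le(\nu\delta)^{1/2}\ell^{-5}$. The constant $K$ and an integer $j$, which determines $N$, are fixed in Section 6. We choose $\nu_0$ last. Implicit constants may depend on all fixed parameters, but not on $\nu$, $\epsilon$ or $t$.

The Leray projection is $\mathbb P$, and $\mathbb Q=I-\mathbb P$. The label $h$ on a vector refers to its $(x,z)$ components. We use the standard local $H^n$ theory of (1.1), under which a solution continues while its $H^n$ norm stays bounded.

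## 2. The linearized equation

For $\xi=(k,\eta,\zeta)\in\mathbb Z\times\mathbb R^2$, put $\xi_h=(k,0,\zeta)$ and $h=|\xi_h|$. Outside the null set $h=0$, define
$$e=\frac{\xi_h}h,\quad s=\frac kh,\quad X=\frac\eta h,\quad\lambda=\langle X\rangle=\frac{|\xi|}h,\quad e_p=\frac{e_2-Xe}\lambda,\quad e^\perp=e\times e_2 .$$
On the Fourier side $D=\partial_t-k\partial_\eta$, so $DX=-s$ and $Dh=Ds=0$.

A divergence-free field has the form $\hat u=Ae_p+Be^\perp$, with $\hat u^2=A/\lambda$. Let
$$Z=(A,\hat\theta),\qquad q=B+\beta^{-1}(e^\perp\cdot e_1)\hat\theta.$$
Since $De_p$ is parallel to $\xi$, the equation $\mathcal L(f,p)=0$ becomes
$$DZ=\mathsf LZ,\qquad Dq=-\kappa|\xi|^2q+O(\nu|\xi|^2)\hat\theta,\tag{2.1}$$
where
$$\mathsf L=\frac\beta\lambda J+\frac{sX}{\lambda^2}\operatorname{diag}(1,0)-|\xi|^2\operatorname{diag}(\kappa,\mu),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

For $T\in[1,\infty]$, define the following functions of $(h,X,T)$:
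$$\mathfrak v=\nu|\xi|^2+T^{-1},\qquad\rho=\lambda\mathfrak v,\qquad\chi=(1+\rho)^{-1}.$$
Since $\rho=\nu h^2\lambda^3+\lambda/T$, we have
$$\rho\le\lambda\partial_\lambda\rho\le3\rho,\qquad\frac{1-\chi}\lambda=\chi\mathfrak v,\qquad\int_{\mathbb R}\chi^2\mathfrak v\,dX\lesssim1.\tag{2.2}$$
For the last bound, use $\rho$ as the variable on $|X|\ge1$.

Choose $c_*\in(0,1)$ with $\sigma=(\frac12-\beta c_*)/\sqrt{1-c_*^2}$. For $\beta>\frac12$, $\beta<\frac12$ and $\beta=\frac12$, take respectively $c_*=\frac1{2\beta}$, $2\beta$ and $\frac{1-4\sigma^2}{1+4\sigma^2}$. Put
$$\varphi(s)=\operatorname{sgn}(s)\min\Big\{\frac{|s|}{2\beta},c_*\Big\},\qquad\sigma_s=\frac{(\frac12-\beta c_*/|s|)_+}{\sqrt{1-c_*^2}},$$
$$\alpha=\varphi(s)\chi\frac X\lambda,\qquad\mathsf B=\begin{pmatrix}1&-\alpha\\-\alpha&1\end{pmatrix}.$$
The function $\sigma_s\in[0,\sigma]$ is Lipschitz in $s$ and vanishes near $s=0$. Also $(1-c_*)I\le\mathsf B\le2I$.

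**Lemma 2.1.** Let $T$ be constant, and let
$$\omega=2\sigma_s\chi/\lambda+C_0|s|(\chi^2\mathfrak v+\lambda^{-3})$$
with $C_0$ large. Then
$$D(\lambda\mathsf B)+\lambda(\mathsf B\mathsf L+\mathsf L^{\top}\mathsf B)\le\big(|s|\omega-\nu|\xi|^2+\tfrac12\mathfrak v\big)\lambda\mathsf B .$$

*Proof.* By direct calculation, the left side divided by $\lambda$ equals
$$\frac{X(s-2\beta\varphi\chi)}{\lambda^2}\operatorname{diag}(1,-1)+D\mathsf B-2|\xi|^2\operatorname{diag}(\kappa,\mu)+O(|s|\chi\mathfrak v).$$
We have $\pm\operatorname{diag}(1,-1)\le(1-c_*^2)^{-1/2}\mathsf B$. By (2.2), the first term is therefore at most $(2|s|\sigma_s\chi/\lambda+C|s|\chi\mathfrak v)\mathsf B$.

Also by (2.2), $|D\mathsf B|\lesssim s^2(\chi^2\mathfrak v+\lambda^{-3})$. The third term is at most $-\nu|\xi|^2\mathsf B$. Finally, $C|s|\chi\mathfrak v\le\frac12\mathfrak v+C^2s^2\chi^2\mathfrak v$. ∎

Define
$$|g(t)|_m=\|g_0\|_m+e^{\nu^{1/3}t}\|g_{\ne}\|_m .$$

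**Lemma 2.2.** Let $\mathcal L(f,p)=0$ and $\operatorname{div}u=0$ for $t\ge t_0\ge0$. Then
$$\|f_0(t)\|_m\lesssim\|f_0(t_0)\|_m,\qquad |f(t)|_m\lesssim|f(t_0)|_{m+1}.$$
If $t_0=0$, then also
$$\langle t\rangle^{\frac12-\sigma}|\theta_{\ne}|_m+\langle t\rangle^{\frac32-\sigma}|u^2_{\ne}|_m\lesssim\|f(0)\|_{H^{m+4}}.$$

*Proof.* Work along $\xi(t)=\xi(0)-kte_2$, and put $I=\nu\int_{t_0}^t|\xi|^2$. If $k=0$, then $|Z(t)|\le e^{-I}|Z(t_0)|$.

If $k\ne0$, the function $\tilde X=-X\operatorname{sgn}s$ increases at rate $|s|$. Lemma 2.1 with $T=\infty$, together with (2.2), gives
$$|Z(t)|\lesssim e^{-I/4}\frac{\mathcal W(t)}{\mathcal W(t_0)}|Z(t_0)|,\qquad\mathcal W=\lambda^{-\frac12+\sigma\operatorname{sgn}\tilde X}.$$
If $\tilde X(t_0)\ge0$, the ratio is at most $1$. Otherwise it is at most $\lambda(t_0)\le\lambda(0)\le\langle\xi(0)\rangle$.

In both cases, Duhamel's formula in (2.1) gives the corresponding bound for $q$. Since $I\ge\nu(t-t_0)^3/12$ for $k\neq0$, the first two claims follow.

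For $t_0=0$ and $k\ne0$, the ratio is at most $\langle\xi(0)\rangle\lambda(t)^{\sigma-1/2}$. Moreover,
$$\lambda(t)^{-1}\lesssim\langle\xi(0)\rangle^2\langle t\rangle^{-1}.\tag{2.3}$$
This proves the last claim. ∎

Now let $1\le T(t)\le2T_*$ and $0\le\dot T\le1$. Define
$$\mathsf g=\frac1{1+\lambda/T}\exp\Big(-\int_{X\operatorname{sgn}s}^\infty\Big(\omega+\frac{|s|\chi}{\ell\lambda}\Big)dX\Big),\qquad\mathsf G=\mathsf g\mathsf B,\qquad Q=\lambda\mathsf g,$$
$$\mathfrak d=\frac{s^2}\lambda+\mathfrak v,\qquad\mathfrak m=\frac{|s|+T^{-1/2}}\lambda+\Big(\frac{\mathfrak v}T\Big)^{1/2}+\nu^{1/2}h .$$
The integrand is even in $X$ and vanishes at $s=0$. Note that $\mathfrak m\ge1/T\ge\nu^{1/2}$.

A prime denotes evaluation at a second frequency $\xi'$. We write $\underline h=\min(h,h')$, $\underline\lambda=\min(\lambda,\lambda')$ and $\bar\lambda=\max(\lambda,\lambda')$.

**Lemma 2.3.**

(a) With $C_2\ge1$ independent of $K$,
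$$D(\lambda\mathsf G)+\lambda(\mathsf G\mathsf L+\mathsf L^\top\mathsf G)\le\big(C_2/T-\mathfrak d/\ell-\mathfrak v/4\big)\lambda\mathsf G.$$

(b) $\nu^{2/3}\lesssim Q\le T$, $\quad Q\mathfrak m^2\lesssim\mathfrak d$, $\quad Q\mathfrak d\gtrsim\delta\mathfrak v$.

(c) If $d\ge1$, $|\xi_h-\xi_h'|\le d$ and $|\eta-\eta'|\le Td$, then
$$(\underline h+d)\,\underline\lambda\,|\mathsf G-\mathsf G'|\lesssim d\,\ell\, T\,(Q\mathfrak m+Q'\mathfrak m').$$

*Proof.* (a) For constant $T$, the exponential contributes the rate $-|s|\omega-s^2\chi/(\ell\lambda)$. The factor $(1+\lambda/T)^{-1}$ contributes at most $1/T$.

Since $|T\partial_T\rho|\le\rho$, (2.2) gives $|T\partial_T(\ln\mathsf g,\alpha)|\lesssim1$. So the time dependence of $T$ costs $O(1/T)$. Now use Lemma 2.1 and $s^2/\lambda\le s^2\chi/\lambda+\mathfrak v$.

(b) Let $\lambda_*$ be the larger of $1$ and the positive root $\lambda$ of $\rho=1$. Then $\lambda_*\le T$. We have $\rho\ge\lambda/\lambda_*$ for $\lambda\ge\lambda_*$, and $\rho\le\lambda/\lambda_*$ for $1\le\lambda<\lambda_*$. Hence
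$$\int_{\mathbb R}\frac\chi\lambda\,dX\le2\ln\lambda_*+C\lesssim\ell,\qquad\lambda_*^{-4\sigma_s}\min(\lambda,T)\lesssim Q\le\min(\lambda,T).\tag{2.4}$$
The upper bound gives $Q\mathfrak m^2\lesssim\mathfrak d$, term by term.

If $\sigma_s=0$, then $Q\gtrsim1$ and we are done. Otherwise $|s|\gtrsim1$, so $h\ge1$ and $\lambda_*\le\nu^{-1/3}$. Then $Q\gtrsim\nu^{2/3}$ and
$$Q\mathfrak d/\mathfrak v\gtrsim\lambda_*^{-4\sigma}\min(\lambda,T)(1+\rho^{-1})\ge\lambda_*^{1-4\sigma}\ge\delta .$$

(c) Regard $\mathsf u=(\ln\mathsf g,\alpha)$ as a function of independent variables $(s,h,X)$. By (2.2) and (2.4),
$$|\partial_s\mathsf u|+|h\partial_h\mathsf u|\lesssim\ell,\qquad|\partial_X\mathsf u|\lesssim\frac{|s|}\lambda+\frac1{T+\lambda}.$$
Also
$$\underline\lambda\,|\mathsf G-\mathsf G'|\lesssim\max(Q,Q')\min(1,|\mathsf u-\mathsf u'|).$$
Since $T\mathfrak m\ge1+T|s|/\lambda$, this settles the case $\underline h\le4d$.

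Let $\underline h\ge4d$. Then $|s-s'|+|\ln(h/h')|\lesssim d/\underline h$. The identity $h(X-X')=\eta-\eta'+(h'-h)X'$ and its symmetric version give
$$|X-X'|\le d(T+\underline\lambda)/\underline h .$$
If $\underline\lambda\ge T$, then $\lambda\ge\underline\lambda/2$ between $X$ and $X'$. If $\underline\lambda\le T$, then $\bar\lambda\le2T$, and the mean of $1/\lambda$ between $X$ and $X'$ is $O(\ell/\bar\lambda)$.

Start from the point with the larger $|s|$. Vary $(s,h)$ first and $X$ second. In both cases we get
$$\underline h\,|\mathsf u-\mathsf u'|\lesssim d\ell\big(1+T\min(|s|,|s'|)/\bar\lambda\big),$$
which proves (c). ∎

## 3. Linear stability of a perturbed shear

Let $a$ be a real function and $b=(b^1,0,b^3)$ a real horizontal field. For $W=(w,\vartheta)$, consider
$$\mathcal L(W,\Pi)+b\cdot\nabla W+w^2\partial_y(b,\beta a)=S,\qquad\operatorname{div}w=0.\tag{3.1}$$
We assume $W\in C_tH^2$ and $DW\in C_tL^2$, which justifies the calculations below. There are two cases.

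- **Case I.** Here $0\le t\le T_*$ and $W(0)=0$. Put $T=1+t$ and $d(\xi)=1+h+|\eta|/T$.
- **Case II.** Here $t\ge T_*$, the coefficients $a,b$ are independent of $x$, and $W_0=0$. Put $T=T_*$ and $d(\xi)=1+|\xi|$.

Define $\|g\|_\pm=\|\mathfrak v^{\pm1/2}\hat g\|$. We use the same notation for functions of $\xi$. Put
$$\mathfrak b=d\,\big(|\hat a|+|\hat b|+|\widehat{Da_y}|+|\widehat{Db_y}|\big).$$

**Proposition 3.1.** Assume that, for some function $r(t)\ge0$,
$$\|d\,\mathfrak b\|_{L^1}\lesssim\epsilon,\tag{3.2}$$
$$T^{1/2}\|S\|_-\lesssim\Upsilon:=\epsilon\nu^{-1/2}\ell^3\|W\|_++r.\tag{3.3}$$
Then, in Case I,
$$\|W(t)\|\le\nu^{-C_3}\sup r.$$
In Case II with $r=0$,
$$\|W(t)\|\le\nu^{-1}e^{-c_0\nu^{1/3}(t-T_*)}\|W(T_*)\|.$$
The constants $C_3$ and $c_0\in(0,\frac12]$ depend only on $\beta,\sigma,C_1$.

*Proof.* For a kernel $\Gamma$, write $[\Gamma]Y(\xi)=\int\Gamma(\xi,\xi')Y(\xi')\,d\xi'$. Inside kernels, $\hat a,\hat b,d,\mathfrak b$ are evaluated at $\xi-\xi'$. The Fourier transform is normalized so that products become convolutions. We have
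$$D[\Gamma]Y=[\Gamma]DY+[\dot\Gamma]Y,\qquad\dot\Gamma=(\partial_t-k\partial_\eta-k'\partial_{\eta'})\Gamma.$$
If $\Gamma=\hat g(\xi-\xi')$, then $\dot\Gamma=\widehat{Dg}(\xi-\xi')$.

We will use the elementary bounds
$$|h-h'|+(\underline h+d)|e-e'|\lesssim d,\qquad|\eta-\eta'|\le\min\{Td,\ (\underline h+d)(\lambda+\lambda')\}.\tag{3.4}$$
Since $|s'|\le|s|+|e-e'|$, they imply
$$|\eta-\eta'|\Big(\frac{|s|}\lambda+\frac{|s'|}{\lambda+\lambda'}\Big)\lesssim d\Big(1+\frac{T|s|}\lambda\Big).\tag{3.5}$$

**Step 0: error terms.** Call $E$ *small* if $T^{1/2}\|E\|_-\lesssim\Upsilon$. Call a function $E$ of $\xi$ *admissible* if $\|E/\mathfrak m\|\lesssim\Upsilon$. Small terms are admissible.

Let $Y$ be any function with $\|Y\|_+\lesssim\|W\|_+$. Since $T^{3/2}\lesssim\nu^{-1/2}\ell^{3/2}$,
$$\epsilon T^{3/2}\lesssim\ell^{-7/2},\qquad\epsilon T\|Y\|\le\epsilon T^{3/2}\|Y\|_+\lesssim\ell^{-3/2}\Upsilon.\tag{3.6}$$
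Young's convolution inequality gives three rules.

**(R1)** A term of $L^2$ norm $O(\epsilon\|Y\|)$ is small. In particular, $[O(\mathfrak b)]Y$ is small.

**(R2)** Let $\Gamma=O(T\mathfrak b)$. Since $(\mathfrak v/\mathfrak v')^{\pm1/2}\lesssim d\ell^{3/2}$, the operator $[\Gamma]$ has norm $O(\epsilon T\ell^{3/2})=o(1)$ for $\|\cdot\|$ and for $\|\cdot\|_\pm$. So it preserves small terms. Moreover, $\nu|\xi|^2[\Gamma]Y$ and $[\Gamma](\nu|\xi|^2Y)$ are small.

**(R3)** The following terms are admissible:
$$\frac{|s|}\lambda[O(T\mathfrak b)]Y,\qquad\frac1\lambda[O(T\mathfrak b)][O(T\mathfrak b)]Y,$$
$$[O(T\mathfrak b)][O(\underline h\mathfrak b)]Y,\qquad[O(\underline h\mathfrak b)][O(T\mathfrak b)]Y.$$
This follows from (3.6), $h'\le d(1+h)$, and
$$\frac{|s|+\epsilon T}\lambda+\epsilon(1+h)\lesssim\mathfrak m.$$

**Step 1: rescaling the temperature.** Let $\tilde D=D+b\cdot\nabla$. Both $\tilde Da_y$ and $\tilde Db_y$ are $O(\epsilon+\epsilon^2T)=O(\epsilon)$ in $L^\infty$. By a Neumann series, multiplication by $a_y/(1-a_y)$ obeys the bounds in (R2).

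Replace $\vartheta$ by $\vartheta/(1-a_y)$ and keep the same name. By (R1) and (R2), modulo small terms,
$$\begin{aligned}\tilde Dw+w^2(e_1+b_y)+\beta(1-a_y)\vartheta e_2+\nabla\Pi&=\kappa\Delta w,\\ \tilde D\vartheta-\beta w^2&=\mu\Delta\vartheta .\end{aligned}\tag{3.7}$$
By (3.4), the kernel of $b\cdot\nabla$ is $H+O(\mathfrak b)$, where
$$H=\tfrac i2\,\underline h\;\hat b\cdot(e+e').$$
The operator $[H]$ is skew-adjoint, and $|H||e-e'|\lesssim\mathfrak b$.

**Step 2: the non-oscillating component.** Let $v=w+\beta^{-1}\vartheta(e_1+b_y)$ and $q=e^\perp\cdot\hat v$.

The term $w^2(e_1+b_y)$ cancels in $\tilde Dv$. The pressure and the buoyancy are orthogonal to $e^\perp$. Hence, by (R1) and (R2),
$$Dq=-[H]q-\kappa|\xi|^2q+O(\nu|\xi|^2)\hat\vartheta+\text{small}.\tag{3.8}$$

**Step 3: the first normal form.** Let $A=e_p\cdot\hat w$ and $R=\widehat{b_y}\cdot e=O(T\mathfrak b)$. We have
$$e_p\cdot e_p'=\frac{1+XX'}{\lambda\lambda'}+O(|e-e'|),\qquad e_p\cdot(e^\perp)'=O(|e-e'|).$$
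So (3.7) gives, modulo small terms,
$$D\binom A{\hat\vartheta}=\mathsf L\binom A{\hat\vartheta}-\begin{pmatrix}\Big[\dfrac{H(1+XX')-XR}{\lambda\lambda'}\Big]A\\[2mm] [H]\hat\vartheta\end{pmatrix}+\frac\beta\lambda\binom{[\widehat{a_y}]\hat\vartheta}0 .$$
Define
$$\mathsf n=\frac{2(1+XX')}{\lambda+\lambda'},\qquad\mathsf j_1=\frac{(1+XX')(X+X')}{\lambda(\lambda+\lambda')^2},\qquad\mathsf j=\mathsf j_1-\frac X\lambda .$$
From $X^2-X'^2=\lambda^2-\lambda'^2$ we get the two identities
$$\frac{1+XX'}\lambda-(X-X')\mathsf j_1=\frac{\lambda'\mathsf n}\lambda,\qquad(X-X')\mathsf j=\mathsf n-\lambda.\tag{3.9}$$
Since $|1+XX'|\le\lambda\lambda'$, we also have
$$|\mathsf n|\le2\underline\lambda,\qquad\frac{|\mathsf j_1|}{\lambda'}+\frac{|\mathsf j|}\lambda+|\partial_{X'}\mathsf j|\lesssim\frac1{\lambda+\lambda'},\qquad|\partial_X\mathsf j|\lesssim\frac1\lambda.\tag{3.10}$$
For the bound on $\mathsf j$ when $\lambda'\ge2\lambda$, use the second identity in (3.9).

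Finally, $\eta-\eta'=\underline h(X-X')+O(d(\lambda+\lambda'))$. Hence
$$R=H(X-X')+O\big((\lambda+\lambda')\mathfrak b\big).\tag{3.11}$$

Set
$$Z_1=\big(A+\beta^{-1}[R\mathsf j]\hat\vartheta,\ \hat\vartheta\big).$$
In the equation for the first component, the term $\beta A/\lambda$ in $D\hat\vartheta$ produces $[R\mathsf j/\lambda']A$. By (3.9)–(3.11), the total kernel acting on $A$ becomes
$$-\frac{H(1+XX')}{\lambda\lambda'}+\frac{R\mathsf j_1}{\lambda'}=-\frac{H\mathsf n}\lambda+O(\mathfrak b).$$
In the second equation, express $\beta A/\lambda$ through $Z_1$. The kernel acting on $\hat\vartheta$ becomes
$$-H-\frac{R\mathsf j}\lambda=-\frac{H\mathsf n}\lambda+O(\mathfrak b).$$
The two kernels agree. Therefore
$$DZ_1=\mathsf LZ_1-\frac1\lambda[H\mathsf n]Z_1+\frac\beta\lambda[\widehat{a_y}]\begin{pmatrix}0&1\\0&0\end{pmatrix}Z_1+E_1.\tag{3.12}$$

Apart from terms that are small by (R1) and (R2), $E_1$ consists of constant multiples of
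$$[\dot R\,\mathsf j+R\,\dot{\mathsf j}]\hat\vartheta,\qquad\frac{sX}{\lambda^2}[R\mathsf j]\hat\vartheta,\qquad[R\mathsf j][H]\hat\vartheta,\qquad[H\mathsf n/\lambda][R\mathsf j]\hat\vartheta.$$
Here $\dot R=O(\mathfrak b)$ and $\dot{\mathsf j}=-s\partial_X\mathsf j-s'\partial_{X'}\mathsf j$. By (3.5), (3.10), (R1) and (R3), $E_1$ is admissible.

**Step 4: the second normal form.** Put
$$\tau=\frac{\lambda'}{\lambda+\lambda'},\qquad\Gamma=\widehat{a_y}\operatorname{diag}\big(\tau(1-\tau),-\tau^2\big),\qquad Z=Z_1+[\Gamma]Z_1 .$$
Using $\tau/\lambda'=(1-\tau)/\lambda$, one checks that
$$\frac{\Gamma J}{\lambda'}-\frac{J\Gamma}\lambda+\frac{\widehat{a_y}}\lambda\begin{pmatrix}0&1\\0&0\end{pmatrix}=-\frac{2\tau(1-\tau)\widehat{a_y}}\lambda J .$$
Hence (3.12) becomes
$$DZ=\mathsf LZ-\frac1\lambda[\mathsf K]Z+E,\qquad\mathsf K=H\mathsf n\,I+2\beta\tau(1-\tau)\widehat{a_y}\,J.\tag{3.13}$$
The remainder $E$ is admissible, because each of its terms is:

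- The term $[\dot\Gamma]Z_1$ and the commutator of $[\Gamma]$ with $sX\lambda^{-2}\operatorname{diag}(1,0)$ are covered by (3.5), (R1) and (R3). Here we use $|\dot\tau|\le(|s|+|s'|)/(\lambda+\lambda')$ and $|\Gamma|\le\tau|\widehat{a_y}|$.
- The viscous commutator is small by (R2).
- The compositions of $[\Gamma]$ with the integral operators in (3.12) and (3.13) are covered by (R3), since $\tau/\lambda'\le1/\lambda$.
- The term $E_1+[\Gamma]E_1$ is admissible. Indeed, $\tau\mathfrak m'\lesssim d(T^{1/2}+\ell^{3/2})\mathfrak m$ and $\epsilon T(T^{1/2}+\ell^{3/2})\lesssim1$.

The operator $[\mathsf K]$ is skew-adjoint. By (3.4) and (3.10),
$$|\mathsf K|\lesssim(|\hat a|+|\hat b|)(\underline h+d)\underline\lambda.\tag{3.14}$$
By (R2), the norms $\|\cdot\|$ and $\|\cdot\|_+$ of $(Z,q)$ are equivalent to those of $W$. Also $\|\vartheta\|_+\lesssim\|Z\|_+$.

**Step 5: the energy.** Let $M=1$ in Case I. In Case II, let
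$$M=\exp\big(\operatorname{sgn}(k)\arctan(\nu^{1/3}\eta)\big),$$
so that $-DM/M+\mathfrak v/4\ge\nu^{1/3}/4$ for $k\ne0$. For a small constant $c_1$, define
$$\mathcal E=\int M\big(\lambda\,\mathsf GZ\cdot\bar Z+c_1\delta\ell^{-1}|q|^2\big)d\xi,\qquad\mathcal D=\int\big(Q\mathfrak d|Z|^2+\delta\mathfrak v|q|^2\big)d\xi .$$
Lemma 2.3(b) gives
$$\nu\|W\|^2\le\mathcal E\le\nu^{-1}\|W\|^2,\qquad\delta\|W\|_+^2+\|Q\mathfrak mZ\|^2\lesssim\mathcal D.\tag{3.15}$$
Thus $E$, and the small term in (3.8), contribute $O(\Upsilon\mathcal D^{1/2})$ to $\dot{\mathcal E}$.

By skew-adjointness, the contribution of $\mathsf K$ is at most
$$\iint|M\mathsf G\mathsf K-\mathsf KM'\mathsf G'|\,|Z||Z'|\,d\xi\, d\xi'.$$
We claim that this kernel is $O\big(d\mathfrak b\,\ell T(Q\mathfrak m+Q'\mathfrak m')\big)$. It has three parts.

- For $(\mathsf G-\mathsf G')\mathsf K$, use (3.14) and Lemma 2.3(c).
- The matrix commutator satisfies $|\mathsf G'\mathsf K-\mathsf K\mathsf G'|\lesssim T\mathfrak b\,Q'|s'|/\lambda'$.
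- In Case II we have $k=k'$, so $|M-M'|\lesssim\nu^{1/3}d$. Use (3.14) and $\nu^{1/3}(1+h)\lesssim T\mathfrak m$.

By (3.6) and (3.15), $\mathsf K$ therefore contributes $O(\ell\epsilon T\|Z\|\mathcal D^{1/2})=O(\Upsilon\mathcal D^{1/2})$.

The term $[H]q$ contributes nothing in Case I. In Case II it contributes
$$O\big(\delta\ell^{-1}\epsilon\nu^{1/3}\|hq\|\|q\|\big)=o(\mathcal D/\ell).$$
After Young's inequality, the viscous coupling in (3.8) costs $O(c_1\delta\ell^{-1}\|Z\|_+^2)$. For small $c_1$, this is absorbed by the dissipation of $Z$, by Lemma 2.3(b).

Combining these bounds with Lemma 2.3(a), we get
$$\dot{\mathcal E}+\frac c\ell\mathcal D\le\Big(\frac{C_2}T-\frac{\nu^{1/3}}4\mathbf 1_{\mathrm{II}}\Big)\mathcal E+C\Upsilon\mathcal D^{1/2}.$$
The hypothesis $\epsilon\le(\nu\delta)^{1/2}\ell^{-5}$ and (3.15) give $\Upsilon\lesssim\ell^{-2}\mathcal D^{1/2}+r$. So, for small $\nu$,
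$$\dot{\mathcal E}\le\Big(\frac{C_2}T-\frac{\nu^{1/3}}4\mathbf 1_{\mathrm{II}}\Big)\mathcal E+\nu^{-1}r^2 .$$
In Case I, Gronwall's inequality loses only the factor $(1+t)^{C_2}$. In Case II, $C_2/T_*\le\nu^{1/3}/8$. Both conclusions now follow from (3.15). ∎

## 4. Adapted coordinates and an approximate solution

The term $u_0^2\partial_yf_{\ne}$ has size $\epsilon^2t$. We remove it by a vertical change of variables.

For a small function $\psi(t,y,z)$, let $\Phi=(x,y+\psi,z)$ and $\check u=u\circ\Phi$. Put
$$U=\big((1+\psi_y)\check u^1,\ \check u^2-\psi_z\check u^3,\ (1+\psi_y)\check u^3\big),\qquad\Theta=\theta\circ\Phi,\qquad P=p\circ\Phi .$$
Then $\operatorname{div}U=(1+\psi_y)(\operatorname{div}u)\circ\Phi$. The operator $D+u\cdot\nabla$ becomes $D+V\cdot\nabla$, where
$$V=\psi e_1+\frac{U-\psi_te_2}{1+\psi_y}.$$
By the chain rule, (1.1) is equivalent to the following system for $F=(U,\Theta)$:
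$$\mathcal L(F,P)=\mathcal N_\psi(F,P),\qquad\operatorname{div}U=0,\tag{4.1}$$
$$\mathcal N_\psi=-V\cdot\nabla F+\mathsf c_1F+\mathsf c_2(F,F)+\mathsf c_3\nabla P+\nu\mathsf c_4\nabla F+\nu\operatorname{div}(\mathsf c_5\nabla F).$$
The tensors $\mathsf c_i$ are smooth functions of $\psi_t$, $\nabla\psi_t$ and the spatial derivatives of $\psi$ of order at most three. They vanish at the origin, and their bounds depend only on $\beta$ and $C_1$.

### The difference equation

**Lemma 4.1.** In Case I or II, let $\bar F=(\bar U,\bar\Theta)$ and $W=(w,\vartheta)$ have divergence-free velocities. Let $\bar V$ be the field $V$ associated with $\bar U$. Suppose that $\psi$ and $\psi_t$ are $O(\epsilon)$ in $W^{4,\infty}$, and that, pointwise,
$$|\bar F|+|\nabla_h\bar F|+T^{-1}|\partial_y\bar F|+T|\bar V^2|\lesssim\epsilon,\qquad|W|\lesssim\nu\epsilon .$$
Suppose also that
$$\mathcal L(W,\Pi)=\mathcal N_\psi(\bar F+W,\bar P+\Pi)-\mathcal N_\psi(\bar F,\bar P)-\mathcal R,$$
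where in Case II the right side is projected onto $k\ne0$. Then (3.1) and (3.3) hold with
$$b=\bar V^h,\qquad a=\bar\Theta/\beta,\qquad r=T\|\mathcal R\|.$$

*Proof.* The difference of the transport terms is
$$-b\cdot\nabla W-\bar V^2\partial_yW-\frac{w\cdot\nabla(\bar F+W)}{1+\psi_y}.$$
Since $\partial_y\bar U^2=-\operatorname{div}_h\bar U^h$ and $\epsilon T\le1$,
$$\frac{w\cdot\nabla\bar F}{1+\psi_y}=w^2\partial_y(b,\beta a)+O(\epsilon|w|).$$
This gives (3.1). We estimate the terms of $S$ in the norm $T^{1/2}\|\cdot\|_-$.

- Terms of size $O(\epsilon|W|)$ contribute $O(\epsilon T^{3/2}\|W\|_+)$.
- The terms containing $\bar V^2\partial_yW$ and $w\cdot\nabla W$ are $O(\epsilon T^{-1}|\nabla W|)$. They contribute $O(\epsilon\nu^{-1/2}\|W\|_+)$.
- The viscous terms contribute $O(\epsilon T^{1/2}\|W\|_+)$.
- Since $\nu T\le1$, multiplication by $\mathsf c_3$ has norm $O(\epsilon)$ for $\|\cdot\|_\pm$. So the pressure term contributes $O(\epsilon T^{1/2}\|\nabla\Pi\|_-)$.

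Let $S^u$ be the velocity part of $S$. Taking the divergence of (3.1) gives
$$\nabla\Pi=\mathbb Q\big(S^u-b\cdot\nabla w-w^2(2e_1+b_y)-\beta\vartheta e_2\big).$$
Hence $\|\nabla\Pi\|_-\lesssim\|S\|_-+T\|W\|_+$. Absorbing the resulting term $\epsilon T^{1/2}\|S\|_-$ proves (3.3). ∎

### The approximate solution

**Lemma 4.2.** Let $j\ge1$ and $N=n+7j+10$. On $[0,T_*]$ there are $\bar F,\bar P,\psi$ with $\operatorname{div}\bar U=0$, $\bar F(0)=f_{in}$ and $\psi(0)=0$, such that:

(a) The residual $\mathcal R=\mathcal L(\bar F,\bar P)-\mathcal N_\psi(\bar F,\bar P)$ satisfies $\|\mathcal R\|_n\lesssim\epsilon\nu^{j/6}$.

(b) In Case I, the hypotheses of Lemma 4.1 on $\psi$ and $\bar F$ hold, and so does (3.2).

(c) The corresponding function $\bar f$ in the original variables satisfies (1.2) and (1.3) on $[0,T_*]$, with $c=1$. Its residual in (1.1) also obeys the bound in (a).

*Proof.* For $m\ge2$, $|\cdot|_m$ is an algebra norm, uniformly in $t$. We have
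$$|\nabla_hg|_m+\langle t\rangle^{-1}|\partial_yg|_m\lesssim|g|_{m+1}.$$
If $\operatorname{div}U=0$, then $t\partial_xU^2=(\partial_y+t\partial_x)U^2+\operatorname{div}_hU^h$. Hence
$$\langle t\rangle|U^2_{\ne}|_m\lesssim|U|_{m+1}.\tag{4.2}$$

Consider triples $\mathcal Y=(F,P,\psi)$ with $\operatorname{div}U=0$ and $\psi=\int_0^tU^2_0\,dt'$. Give them the norm
$$[\mathcal Y]_m(t)=\sup_{[0,t]}\big(|F|_m+|\nabla P|_m+\|\psi\|_{H^m}\big).$$
For such triples $V^2=U^2_{\ne}/(1+\psi_y)$. So (4.2) compensates for the factor $t$ in $\partial_yF$. Also $\nu\langle t\rangle^2\le1$. Writing $\mathcal N(\mathcal Y)=\mathcal N_\psi(F,P)$, we obtain for small triples
$$|\mathcal N(\mathcal Y)-\mathcal N(\tilde{\mathcal Y})|_m\lesssim\big([\mathcal Y]_{m+4}+[\tilde{\mathcal Y}]_{m+4}\big)[\mathcal Y-\tilde{\mathcal Y}]_{m+4}.\tag{4.3}$$

If $\mathcal L(F,P)=S=(S^u,S^\theta)$, then
$$[\mathcal Y]_m(t)\lesssim\|F(0)\|_{H^{m+3}}+\langle t\rangle\sup_{[0,t]}|S|_{m+3}.\tag{4.4}$$
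For $F$, this follows from Lemma 2.2 and Duhamel's formula. For $P$ and $\psi$, use
$$\nabla P=\mathbb Q(S^u-2U^2e_1-\beta\Theta e_2),\qquad\beta\psi=\Theta_0(t)-\Theta_0(0)-\int_0^t(\mu\Delta\Theta_0+S_0^\theta)\,dt'.$$

Set $\mathcal Y^{(0)}=0$. Define $\mathcal Y^{(i+1)}$ by solving
$$\mathcal L(F^{(i+1)},P^{(i+1)})=\mathcal N(\mathcal Y^{(i)}),\qquad F^{(i+1)}(0)=f_{in}.$$
We have $\epsilon\langle T_*\rangle\le\nu^{1/6}$. By (4.3), (4.4) and induction,
$$[\mathcal Y^{(i+1)}-\mathcal Y^{(i)}]_{N-3-7i}(t)\lesssim\epsilon(\epsilon\langle t\rangle)^i,\qquad0\le i<j .$$
Take $(\bar F,\bar P,\psi)=\mathcal Y^{(j)}$. Then $[\mathcal Y^{(j)}]_{n+14}\lesssim\epsilon$ and $\mathcal R=\mathcal N(\mathcal Y^{(j-1)})-\mathcal N(\mathcal Y^{(j)})$. This gives (a). Together with (4.2), it also gives the pointwise bounds in (b).

In Case I we have $\|d^2\hat g\|_{L^1}\lesssim\|g\|_4$. For (3.2) it remains to show that $\|D\partial_y(a,b)\|_4\lesssim\epsilon$. Use $D\partial_y=\partial_yD-\partial_x$. By the equation, $\partial_yD(\bar U^h,\bar\Theta)$ is a combination of
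$$\operatorname{div}_h\bar U^h,\qquad\nabla_h\partial_y\bar P,\qquad\nu\partial_y\Delta\bar F,\qquad\partial_y\mathcal N(\mathcal Y^{(j-1)}).$$
Each is $O(\epsilon)$, since $\nu\langle t\rangle^3e^{-\nu^{1/3}t}+\epsilon\langle t\rangle\lesssim1$. Passing from $\bar U^h$ to $b=\psi e_1+\bar U^h/(1+\psi_y)$ adds only $O(\epsilon+\epsilon^2\langle t\rangle)$. This proves (b).

For (c), note that $F^{(1)}$ is the linear solution and that
$$|\bar F-F^{(1)}|_{n+14}\lesssim\epsilon^2\langle t\rangle\le\epsilon\langle t\rangle^{-1/2}.$$
By Lemma 2.2 and (4.2), $\bar F$ satisfies (1.2) and (1.3).

In the moving frame, $\Phi$ is the map $(x,y,z)\mapsto(x-t\psi,y+\psi,z)$. It is $O(\epsilon T_*)$-close to the identity in $C^{n+2}$, and it commutes with translations in $x$. So composition with $\Phi^{\pm1}$ preserves all the norms involved, up to constants.

Finally, $\bar u^2\circ\Phi=\bar U^2+\psi_z\bar U^3/(1+\psi_y)$. The last term is $O(\epsilon^2)=O(\epsilon\langle t\rangle^{-3/2})$ in $|\cdot|_n$. ∎

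## 5. The zero mode for long times

In this section, time norms are taken over a finite interval $[t_0,t_1]$. Put
$$\mathsf X(g)=\|g\|_{L^\infty H^n}+\nu^{1/2}\|\nabla g\|_{L^2H^n}.$$

**Proposition 5.1.** Let $f$ solve (1.1). Suppose that $\mathsf X(f_0)\lesssim\epsilon$ and $\|(u_{\ne}\otimes f_{\ne})_0\|_{L^2H^n}\le\nu\epsilon$. Then
$$\mathsf X(f_0)\le C_4\|f_0(t_0)\|_{H^n}+\epsilon,\qquad C_4=C_4(\beta,C_1,n).$$

*Proof.* Work on $\mathbb R^2_{y,z}$ and drop the subscript $0$. Let $\mathbf u=(u^2,u^3)$. For a small constant $c_2$, let
$$\phi=\big(\mathbf u,\ \theta,\ c_2(u^1+\theta/\beta)\big).$$
Let $\mathbb P$ act as the identity on the last two components. Then
$$\partial_t\phi-\beta\mathbb P\mathcal J\phi=\mathsf D\Delta\phi-\mathbb P(\mathbf u\cdot\nabla\phi)+\mathbb P\operatorname{div}\mathsf F=:\mathcal G,\tag{5.1}$$
where $\mathcal J\phi=((-\theta,0),u^2,0)$ and $\|\mathsf F\|_{L^2H^n}\lesssim\nu\epsilon$.

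The matrix $\mathcal J$ is skew. The constant matrix $\mathsf D=O(\nu)$ commutes with $\mathbb P$, and its symmetric part is at least $\nu/2$ if $c_2$ is small.

Define the good components and their norm by
$$\mathcal T\phi=(u^3,\varpi),\qquad\varpi=\partial_y^2\Delta^{-1}\theta,\qquad\mathsf S=\|\mathcal T\phi\|_{L^2W^{n-1,\infty}}<\infty .$$

**Step 1: a Strichartz estimate.** On divergence-free fields, the group $e^{t\beta\mathbb P\mathcal J}$ acts on $(\mathbf u,\theta)$ with phases $e^{\pm i\beta t\zeta/|\xi|}$. The symbol of $\mathcal T$ contains the factor $\eta/|\xi|$.

Let $P_R$ be the dyadic projection to $|\xi|\sim R$. In polar coordinates, the $TT^*$ kernel at frequency one has the form
$$\int_0^{2\pi}e^{\pm i\beta t\sin\omega}\cos^2\omega\;\mathcal A\big(|(y,z)|\cos(\omega-\omega_0)\big)\,d\omega,$$
with $\mathcal A$ a fixed Schwartz function. The last factor has uniformly bounded variation in $\omega$. One integration by parts, using one factor $\cos\omega$, bounds the kernel by $C\langle t\rangle^{-1}$.

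By $TT^*$ and scaling, on any interval $I$,
$$\|\mathcal TP_Re^{t\beta\mathbb P\mathcal J}g\|_{L^2(I)L^\infty}\lesssim R\ln^{1/2}(2+|I|)\,\|P_Rg\|.$$

Now suppose that $g=\mathbb Pg$ solves $(\partial_t-\beta\mathbb P\mathcal J-\mathsf D\Delta)g=S$. Put $t_R=(\nu R^2)^{-1}$. Split $[t_0,t_1]$ into intervals with lengths in $[t_R,2t_R]$. On each one, apply Duhamel's formula from a time at which $\|P_Rg\|$ is minimal, treating $\mathsf D\Delta g$ as a force. If $t_1-t_0<t_R$, start from $t_0$ instead. Summing the squares gives
$$\|\mathcal TP_Rg\|_{L^2L^\infty}\lesssim\ln^{1/2}(2+t_R)\Big(R\|P_Rg(t_0)\|+\nu^{\frac12}R^2\|P_Rg\|_{L^2L^2}+\nu^{-\frac12}\|P_RS\|_{L^2L^2}\Big).\tag{5.2}$$

**Step 2: removing $u^2\partial_y\phi$.** Let the subscript $<$ denote a smooth cutoff to $|\xi|\lesssim\nu^{-1/2}$. Put
$$\mathcal B=\beta^{-1}\mathbb P(\theta\,\partial_y\phi_<),\qquad g=\phi+\mathcal B .$$
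Product estimates give
$$\mathsf X(\mathcal B)+\|\mathcal B\|_{L^2H^n}\lesssim\nu^{-1/2}\epsilon^2,\qquad\|\mathcal G\|_{L^2H^{n-1}}+\|\mathcal G_<\|_{L^2H^n}\lesssim\epsilon.\tag{5.3}$$
Since $\partial_t\theta=\beta u^2+\mathcal G^\theta$, the force in the equation for $g$ is
$$\begin{aligned}S={}&-\mathbb P\big(u^2\partial_y(\phi-\phi_<)\big)+\beta^{-1}\mathbb P\big(\mathcal G^\theta\partial_y\phi_<+\theta\,\partial_y\mathcal G_<\big)-\mathsf D\Delta\mathcal B+\mathbb P\operatorname{div}\mathsf F\\&-\mathbb P(u^3\partial_z\phi)-\mathbb P(\theta\,\partial_y\mathbb Q\mathcal J\phi_<)+\mathbb P\mathcal J\mathbb Q(\theta\,\partial_y\phi_<).\end{aligned}$$
The first line is $O(\epsilon^2+\nu\epsilon)$ in $L^2H^{n-1}$. This follows from (5.3) and $\|\phi-\phi_<\|_{L^2H^n}\lesssim\epsilon$.

For the second line, note that $\partial_y\mathbb Q\mathcal J\phi=-\nabla\varpi$ and $\partial_y\mathbf u=\nabla^\perp u^3$, where $\nabla^\perp=(-\partial_z,\partial_y)$. Thus
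$$\mathbb P(\theta\,\partial_y\mathbb Q\mathcal J\phi_<)=\mathbb P(\varpi_<\nabla\theta),\qquad\mathbb Q(\theta\,\partial_y\phi_<)=-\mathbb Q(u^3_<\nabla^\perp\theta).$$
So every term in the second line contains an undifferentiated good component. Consequently
$$\|S\|_{L^2H^{n-1}}\lesssim\epsilon(\mathsf S+\epsilon+\nu).\tag{5.4}$$

**Step 3: closing the estimates.** We bound $\mathsf S$ in three frequency ranges.

- For $R\ge\nu^{-1/2}$, Bernstein's inequality gives $\sum_RR^{-1}\|\nabla\phi\|_{L^2H^n}\lesssim\epsilon$.
- For $R\le\nu$, apply (5.2) to $\phi$ itself. Its force has norm $O(R\epsilon)$, because $\|\phi\|_{L^4L^4}^2\lesssim\nu^{-1/2}\epsilon^2\le\epsilon$. These frequencies contribute $O(\epsilon)$.
- There are $O(\ell)$ remaining dyadic frequencies. Apply (5.2) to $g$ and Bernstein's inequality to $\mathcal B$, and sum by Cauchy–Schwarz.

The result is
$$\mathsf S\lesssim\ell\epsilon+\ell\nu^{-1/2}\epsilon(\mathsf S+\epsilon+\nu).$$
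Since $\ell\nu^{-1/2}\epsilon\le\ell^{-4}$, we get $\mathsf S\lesssim\ell\epsilon$. By (5.4), $\nu^{-1/2}\|S\|_{L^2H^{n-1}}=o(\epsilon)$.

Now combine the $H^{n-1}$ energy estimate for $\nabla g$, the $L^2$ energy estimate for (5.1), and (5.3). They give $\mathsf X(\phi)\le C\|\phi(t_0)\|_{H^n}+o(\epsilon)$, with $C$ independent of the constant in the hypothesis. ∎

## 6. Proof of Theorem 1

We first record a crude parabolic estimate. Suppose that $g$ has divergence-free velocity and
$$\mathcal L(g,\pi)=\operatorname{div}\mathsf F+S,\qquad\|\mathsf F\|_{H^n}\le\nu^{-n}\|g\|_{H^n}.$$
The $H^n$ energy estimate produces the error $C\nu^{-2n-1}\|g\|_{H^n}^2+\|S\|_{H^n}^2$. Interpolating $H^n$ between $L^2$ and $H^{n+1}$ gives
$$\frac d{dt}\|g\|_{H^n}^2+\|g\|_{H^n}^2+\frac\nu2\|\nabla g\|_{H^n}^2\le\nu^{-C(n)}\|g\|^2+\|S\|_{H^n}^2.\tag{6.1}$$
Below, $C_5$ and $C_6$ depend only on $\beta,\sigma,C_1,n$. In particular, they do not depend on $K$ or $j$.

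**The interval $[0,T_*]$.** Take $\psi$, $\bar F$ and $\bar f$ from Lemma 4.2. Consider an interval starting at $0$ on which $\|f-\bar f\|_{H^n}\le\nu\epsilon$.

Transform $f$ using the same $\psi$, and put $W=F-\bar F$. Lemma 4.1 and Case I of Proposition 3.1 give
$$\|f-\bar f\|\lesssim\|W\|\lesssim\nu^{j/6-C_3-1}\epsilon.$$
We have $\|g\|_{H^n}\lesssim\langle t\rangle^n\|g\|_n$ for every $g$, and conversely. So (6.1) applies to $f-\bar f$ and yields
$$\mathsf X(f-\bar f)\le\nu^{j/6-C_5}\epsilon.$$

Given $K$, choose $j\ge6(C_5+K+n+2)$. The bootstrap then closes on $[0,T_*]$, and the error is at most $\nu^{K+n+2}\epsilon$.

On this interval $e^{-\nu^{1/3}t}\ge\nu^K$, with equality at $T_*$. By Lemma 4.2(c), the estimates (1.2) and (1.3) therefore hold on $[0,T_*]$. Moreover, for a constant $C_*$,
$$\|f_0(T_*)\|_{H^n}\le C_*\epsilon,\qquad\|f_{\ne}(T_*)\|_{H^n}\le\nu^{K-n}\epsilon.\tag{6.2}$$

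**The interval $[T_*,\infty)$.** Consider an interval $[T_*,t_1]$ on which
$$\mathsf X(f_0)\le2(C_4C_*+1)\epsilon,\qquad\|f_{\ne}(t)\|_{H^n}\le\nu^{n+2}\epsilon\,e^{-c_0\nu^{1/3}t}.\tag{6.3}$$
Proposition 5.1 improves the first bound by a factor of two.

For the second bound, define a new $\psi$ by
$$\Phi^{-1}(x,y,z)=(x,\ y-\theta_0/\beta,\ z).$$
By (6.3) and the equation for $f_0$, the pair $(\psi,F_0)$ is $O(\epsilon)$ in $H^n$. Its time derivative is $O(\epsilon)$ in $H^{n-2}$.

Take $\bar F=F_0$, $\bar P=P_0$ and $W=F_{\ne}$. The component $V^2$ is the material derivative of the new vertical coordinate. Hence
$$\bar V^2\circ\Phi^{-1}=u_0^2-\beta^{-1}(\partial_t+u_0\cdot\nabla)\theta_0=\beta^{-1}\big((u_{\ne}\cdot\nabla\theta_{\ne})_0-\mu\Delta\theta_0\big)=O(\nu\epsilon).$$
Since $n\ge10$, (3.2) and the pointwise hypotheses of Lemma 4.1 hold in Case II. The function $\mathcal N_\psi(\bar F,\bar P)$ is independent of $x$, so that lemma applies with $\mathcal R=0$.

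Proposition 3.1, the bound (6.2), and (6.1) for $f_{\ne}$ now give
$$\|f_{\ne}(t)\|_{H^n}\le\nu^{K-C_6}\epsilon\,e^{-c_0\nu^{1/3}(t-T_*)}\le\nu^{K/2-C_6}\epsilon\,e^{-c_0\nu^{1/3}t}.$$
We may assume $C_6\ge n$ and $C_4\ge1$. Fix $K=2(C_6+n+3)$. Then (6.3) holds near $T_*$ and is strictly improved on every interval where it holds.

So the solution is global, and (6.3) holds for all $t\ge T_*$. This gives (1.2). It also gives (1.3) with $c=c_0/2$, because $(\nu\langle t\rangle)^{n+2}e^{-c_0\nu^{1/3}t/2}\lesssim1$. ∎

## 7. Proof of Theorem 2

The idea is that horizontal self-advection creates horizontal divergence of size $\epsilon^2t$, whereas (1.4) allows only $\epsilon t^{-1/2}$.

Let $G=e^{-y^2-z^2}$ and $v=(-\partial_z,0,\partial_x)(G\cos x)$. A direct calculation gives
$$\operatorname{div}(v\cdot\nabla v)_{\ne}=(GG_{zz}-G_z^2)\cos2x=-2G^2\cos2x\not\equiv0.\tag{7.1}$$

Suppose that (1.4) holds along a sequence $\nu\to0$. Put $\tau=\epsilon^{-2/3}\ell$. Then $\epsilon\tau\ell^3\to0$, and $\nu\tau^3\to0$ because $\gamma<\frac12$. We work on $[0,2\tau]$ and write $\mathcal M=u\cdot\nabla f$.

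**The zero mode is negligible.** We have $\mathcal M_0=\operatorname{div}(u\otimes f)_0=O(\epsilon^2)$ in $H^9$, and $f_0(0)=0$. Lemma 2.2, the equation and (1.4) give
$$\|f_0\|_9+\|\partial_tf_0\|_7\lesssim\epsilon^2\langle t\rangle,\qquad\|\mathcal M\|_9\lesssim\epsilon^2+\epsilon^3\langle t\rangle^2.$$
The velocity equation can be written as
$$Du=-u^2e_1+2\mathbb Q(u^2e_1)-\beta\mathbb P(\theta e_2)+\kappa\Delta u-\mathbb P\mathcal M^u.\tag{7.2}$$
The symbol of $\theta\mapsto\mathbb P(\theta e_2)$ has size $1/\lambda$. By (2.3) and (1.4),
$$\|Df_{\ne}\|_8\lesssim\epsilon\langle t\rangle^{-3/2}+\nu\epsilon\langle t\rangle^2+\epsilon^2+\epsilon^3\langle t\rangle^2 .$$
The time integral of the right side is $O(\epsilon\ell^3)$. Since $\partial_t\mathcal M_0=\operatorname{div}(D(u\otimes f))_0$, it follows that
$$\int_0^{2\tau}\|\partial_t\mathcal M_0\|_6\,dt\lesssim\epsilon^2\ell^3+\epsilon^4\tau^3\lesssim\epsilon^2\ell^3 .$$

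The linear zero-mode system is autonomous, and $\partial_tf_0(0)=O(\epsilon^2)$. Applying Lemma 2.2 to $\partial_tf_0$ gives $\|\partial_tf_0\|_6\lesssim\epsilon^2\ell^3$. The temperature equation then gives $\|u_0^2\|_6\lesssim\epsilon^2\ell^3$. Therefore
$$\|u^2\partial_yf\|_6\lesssim\epsilon^2\big(\langle t\rangle^{-1/2}+\epsilon\tau\ell^3\big),\qquad\|\mathcal M\|_6\lesssim\epsilon^2.\tag{7.3}$$

**The profile barely changes.** The linear solution has $u^2=\theta=0$ and $Du=\kappa\Delta u$. In the moving frame its velocity is $\epsilon v+O(\epsilon\nu\tau^3)$.

By (7.3) and Lemma 2.2, the profile of $u$ is $\epsilon(v+o(1))$ in $H^5$. Using (7.3) again, on $[\tau,2\tau]$ the profile of $u\cdot\nabla u^h$ is $\epsilon^2(v\cdot\nabla v+o(1))$ in $H^4$.

**The contradiction.** Let $g=\operatorname{div}_hu^h_{\ne}=-\partial_yu^2_{\ne}$. By (1.4),
$$\|g\|_9\lesssim\epsilon\tau^{-1/2}\qquad\text{on }[\tau,2\tau].$$
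The horizontal part of $\mathbb Q$ has a symbol of size $1/\lambda$. So (2.3) and (7.2) give, in $L^2$ and on this interval,
$$Dg=-\operatorname{div}_h(u\cdot\nabla u^h)_{\ne}+O\big(\epsilon\tau^{-3/2}+\nu\epsilon\tau^{3/2}+\epsilon^2\tau^{-1}\big).$$
Integrate over $[\tau,2\tau]$ in the moving frame and use (7.1). We obtain $\epsilon^2\tau\lesssim\epsilon\tau^{-1/2}$, that is, $\ell^{3/2}\lesssim1$. This is false for small $\nu$. ∎
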